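\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Hyp}[equation]{Hypotheses}
\newtheorem{Rec}[equation]{Recollection}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Defres}{Defres}
\DeclareMathOperator{\Lift}{Lift}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
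\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Dade}{\mathsf{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\hAut}{\widehat{\Aut}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\tristars}{\begin{center}$*\;*\;*$\end{center}}

\begin{document}

\title{Gluing the local sources of a block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p$ odd, we prove that the endo-permutation modules attached to the centric Brauer pairs of any $p$-block come from a single fusion-stable endo-permutation module of the defect group. We compute this module from character degrees, by extending Wielandt's fixed point formula to characters of defect zero. As an application we glue the K\"ulshammer-Puig classes.
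\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{gluing problems} of block theory ask whether the invariants of a block at its various centric subgroups are pieces of one global invariant. Let $k$ be an algebraically closed field of characteristic~$p$. Consider a block of a finite group algebra $kG$, with maximal Brauer pair $(D,e_D)$ and fusion system~$\FF$. If $Q\le D$ is $\FF$-centric and $(Q,e_Q)\le(D,e_D)$, then $kC_G(Q)e_Q$ has a unique simple module~$V_Q$. This module gives rise to two classes
\begin{equation}\label{eq:two-classes}
w_Q\in\Dade(N_D(Q)/Q)\qquad\textrm{and}\qquad\alpha_Q\in H^2(\Aut_\FF(Q);k^\times).
\end{equation}
The first lies in the Dade group of endo-permutation modules. It is the \emph{source} of the extension of $V_Q$ to $N_D(Q)C_G(Q)/Q$. The second is the \emph{K\"ulshammer-Puig class}~\cite{KP90}, which obstructs the extension of $V_Q$ to $N_G(Q,e_Q)$ and enters the statement of the weight conjectures; see~\cite{KLLS19}.

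The gluing problem for sources asks for an $\FF$-stable class in $\Dade(D)$ having all the $w_Q$ as its local components; see Linckelmann-Mazza~\cite{LM09}. Here $v\in\Dade(D)$ is \emph{$\FF$-stable} if its restriction along any morphism $Q\to D$ of $\FF$ equals $\Res^D_Qv$. The gluing problem for cocycles, posed in~\cite{Lin04}, asks for a class on the category $\FF^c$ of centric subgroups restricting to all the~$\alpha_Q$.

Compatible families in Dade groups do not always glue. Their obstruction theory was developed by Bouc-Th\'evenaz~\cite{BT08}, Bouc~\cite{Bou09} and Co\c{s}kun-Yal\c{c}{\i}n~\cite{CY}, and for fusion systems in~\cite{LM09}.

\tristars

We prove that, for odd~$p$, the families coming from blocks always glue. The solution can be read off from the integers
\begin{equation}\label{eq:betaQ}
\beta_Q:=\frac{|C_G(Q):Z(Q)|}{\dim V_Q}.
\end{equation}
The positive rationals congruent to $\pm1$ modulo $p$ form a free abelian group~$\Lambda$. So we can fix, once for all blocks, a homomorphism $\lambda\colon\Lambda\to\bbZ$ such that $x\equiv(-1)^{\lambda(x)}$ modulo~$p$. Let $\Psi_D$ be Bouc's map from functions on the subgroups of $D$ to the Dade group (Recollection~\ref{Rec:syzygies}).

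\begin{Thm}[Theorem~\ref{Thm:sources}]\label{Thm:intro-sources}
Let $p$ be odd. For every block as above, set $h(Q)=\lambda(\beta_Q/\beta_D)$ if $Q$ is centric and $h(Q)=0$ otherwise. Then $h$ is well-defined, the class $v=\Psi_D(h)\in\Dade(D)$ is $\FF$-stable, and
\[
\Defres^D_{N_D(Q)/Q}(v)=w_Q\qquad\textrm{for every $\FF$-centric subgroup }Q\le D.
\]
\end{Thm}

The main ingredient is a relation between character degrees. Let a $p$-group $P$ act on a finite group $N$ and fix an irreducible character $\theta$ of defect zero, in such a way that $P$ is a defect group of the block of $N\rtimes P$ above~$\theta$. For each $K\le P$ the Dade-Glauberman-Nagao correspondence gives a character $\theta_K$ of $C_N(K)$. We call $\beta(K)=|C_N(K)|/\theta_K(1)$ its \emph{codegree}.

\begin{Thm}[Theorem~\ref{Thm:delta}]\label{Thm:intro-Wielandt}
If $p$ is odd and $P\simeq C_p\times C_p$, then
\[
\beta(1)\,\beta(P)^p=\prod_{K\le P,\ |K|=p}\beta(K).
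\]
\end{Thm}

For $\theta=1$ this is Wielandt's formula~\cite{Wie60} for coprime actions. In general $p$ may divide~$|N|$.

\tristars

To pass from sources to cocycles we use the functoriality of the Brauer quotient. This resembles the viewpoint of Balmer and Dell'Ambrogio~\cite{BD}, who treat the Green correspondence, after Green~\cite{Gre72}, as a functor between additive quotient categories. On objects, that functor is what relates $\theta$ to~$\theta_P$. On morphisms, it carries the intertwiners defining $\alpha_Q$ to those defining $\alpha_R$ for $Q\trianglelefteq R$, provided the source is trivial. Theorem~\ref{Thm:intro-sources} lets us make all sources trivial at once. With a separate argument for $p=2$, we get:

\begin{Cor}[Theorem~\ref{Thm:cocycles}]\label{Cor:intro-cocycles}
For every prime $p$ and every block, there is a class in $H^2(\FF^c;k^\times)$ whose restriction to $\Aut_\FF(Q)$ is $\alpha_Q$ for all centric~$Q$.
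\end{Cor}

\begin{Rem}
We claim no priority for the statement of Corollary~\ref{Cor:intro-cocycles}. Special cases are due to Park~\cite{Par10}, and Libman~\cite{Lib10} showed that a natural cohomological sufficient condition can fail. The general statement appears in Puig's preprint~\cite{Pui15}, where it is derived from a transitive system of comparison maps given by \cite[Theorem~11.32]{Pui09}. Our last step (Lemma~\ref{Lem:assemble}) parallels that derivation, but we construct the comparison maps independently. Example~\ref{Exa:no-transport} explains why our construction needs Theorem~\ref{Thm:intro-sources}: for odd~$p$, there is no transitive rule of this kind valid for all endo-permutation modules.
\end{Rem}

\begin{Rem}
The proof of Theorem~\ref{Thm:intro-Wielandt} uses the classification of finite simple groups. Along the way we must also control the source of~$\theta$. Salminen~\cite{Sal08} reduced that question to a short list of simple groups, and our reduction follows the same pattern. We do not settle the gluing of sources for $p=2$, where cyclic sections of order four and quaternion sections also have to be considered.
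\end{Rem}

Sections~\ref{sec:triples}--\ref{sec:simple} deal with codegrees and Sections~\ref{sec:sources}--\ref{sec:cocycles} with gluing. For standard facts about blocks and fusion systems we refer to~\cite{Lin18}.

\section{Additive quotients and Dade algebras}\label{sec:prelim}

Modules are finitely generated and $P$ denotes a finite $p$-group. We fix a large enough complete discrete valuation ring $\OO$ of characteristic zero with residue field~$k$, and regard characters as complex-valued.

\begin{Rec}[\cite{Gre72,BD}]\label{Rec:Green}
Let $\MM(H)$ be the category of $kH$-modules, or that of $\OO H$-lattices. Write $\MM(H;\mathfrak X)$ for the summands of sums of objects induced from members of~$\mathfrak X$. Given $P\le H\le\Gamma$, put $\mathfrak X=\{P\cap{}^gP\}$ and $\mathfrak Y=\{H\cap{}^gP\}$, where $g$ runs through $\Gamma\smallsetminus H$. Induction gives the \emph{Green equivalence}
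\[
\MM(H;P)/\MM(H;\mathfrak X)\overset{\sim}{\longrightarrow}\MM(\Gamma;P)/\MM(\Gamma;\mathfrak X).
\]
Its inverse restricts to $H$ and discards the summands in $\MM(H;\mathfrak Y)$.
\end{Rec}

\begin{Rec}\label{Rec:Brauer}
Over $k$, let $\overline{\MM}(P)$ be the additive quotient of $\MM(P)$ by the modules induced from proper subgroups. Then $\Hom_{\overline\MM(P)}(k,V)$ is the Brauer quotient $V(P)$, and $\End_{\overline\MM(P)}(V)=\End_k(V)(P)$. We have $(kX)(P)\cong k[X^P]$ for every $P$-set~$X$. Hence for permutation modules and $Q\trianglelefteq P$ there are natural isomorphisms
\begin{gather*}
(V\otimes V')(P)\cong V(P)\otimes V'(P),\qquad V(Q)(P/Q)\cong V(P),\\
\End_k(V)(P)\cong\End_k(V(P)).
\end{gather*}
Summands of permutation $kP$-modules are permutation modules. When $Q$ acts trivially on $V$ we also write $V(P)$ for $V(P/Q)$, if the context makes clear that $V$ is regarded as a module for~$P/Q$.
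\end{Rec}

\begin{Rec}[\cite{Dad78,BT00}]\label{Rec:Dade}
A \emph{Dade $P$-algebra} is a matrix algebra $S$ over $k$ with an action of $P$ that permutes a basis, and such that $S(P)\neq0$. Writing $S=\End_k(V)$, the action comes from a unique action on~$V$. Up to isomorphism $V$ has a unique indecomposable summand with vertex~$P$, its \emph{cap}. The class $[S]$ in the Dade group $\Dade(P)$ records the cap. Addition is the tensor product and $-[S]=[S^{\mathrm{op}}]$. We use the following facts.
\begin{enumerate}[(1)]
\item We have $[S]=0$ if and only if $V$ is a permutation module. If $f\in S^P$ is an idempotent with $\Br_P(f)\ne0$, then $[fSf]=[S]$.
\item For $R\trianglelefteq U\le P$, the algebra $S(R)$ is a Dade $U/R$-algebra. This defines transitive homomorphisms $\Defres^P_{U/R}\colon\Dade(P)\to\Dade(U/R)$. Inflation and tensor induction are homomorphisms too.
\item Let $p$ be odd. Then $\Dade(C_p)=\bbZ/2$, the two caps having dimensions $1$ and $p-1$. For $E\simeq C_p\times C_p$ we have
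\[
\Dade(E)=\bbZ\cdot[\Omega k]\ \oplus\bigoplus_{|K|=p}\Inf^E_{E/K}\Dade(E/K).
\]
We write $\nu\colon\Dade(E)\to\bbZ$ for the first coordinate. It is invariant under $\Aut(E)$. A class is determined by $\nu$ and its deflations to the groups~$E/K$.
\item Let $p$ be odd. A class in $\Dade(P)$ is zero if its image under $\Defres$ vanishes on all sections isomorphic to $C_p$ or $C_p\times C_p$ \cite[Theorem~13.1]{CT05}.
\end{enumerate}
\end{Rec}

\begin{Rec}[\cite{Alp01,Bou00,Bou04}]\label{Rec:syzygies}
Let $X$ be a finite $P$-set. To avoid singletons we assume that $X$ is the disjoint union of two copies of a $P$-set. Put $\Delta X=\ker(kX\to k)$ if $X\neq\varnothing$, and $\Delta\varnothing=k$. Then $\Sigma(X):=\End_k(\Delta X)$ is a Dade $P$-algebra, and for $Q\trianglelefteq P$ we have
\begin{equation}\label{eq:Sigma}
\Sigma(X)(Q)\cong\Sigma(X^Q).
\end{equation}
If $X^Q=\varnothing$ both sides are~$k$. Otherwise $\Delta X$ is a summand of $kX$ over $Q$ and \eqref{eq:Sigma} is induced by $(\Delta X)(Q)\cong\Delta(X^Q)$. These isomorphisms are therefore natural for isomorphisms of $(P,X)$, and transitive in~$Q$.

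Let $\omega_X(K)$ be $1$ if $X^K\ne\varnothing$ and $0$ otherwise. The $\omega_X$ span the group of conjugation-invariant integer functions on the subgroups of~$P$. By~\cite{Bou04}, there is a homomorphism $\Psi_P$ from this group to $\Dade(P)$ with $\Psi_P(\omega_X)=[\Sigma(X)]$ for all~$X$. It commutes with isomorphisms, and \eqref{eq:Sigma} gives $\Defres^P_{U/R}\Psi_P(h)=\Psi_{U/R}(K/R\mapsto h(K))$. For odd~$p$, evaluation on the functions $\omega_{P/K}$ shows that
\begin{equation}\label{eq:Psi}
\begin{aligned}
\Psi_{C_p}(h)&=h(1)-h(C_p)\ \bmod 2,\\
\nu(\Psi_E(h))&=h(1)+p\,h(E)-\textstyle\sum_{|K|=p}h(K).
\end{aligned}
\end{equation}
For $p=2$, the image of $\Psi_P$ contains $2\,\Dade(P)$, by~\cite{Bou06}.
\end{Rec}

\section{Green correspondents in defect zero}\label{sec:triples}

Twisted group algebras will make the induction of Section~\ref{sec:delta} run smoothly.

\begin{Def}
A \emph{$P$-triple} $(N,A,e)$ consists of a finite group $N$ with an action of~$P$, a twisted group algebra $A=\bigoplus_{x\in N}A_x$ over $k$ on which $P$ acts by automorphisms with ${}^uA_x=A_{{}^ux}$, and a $P$-fixed block $e$ of $A$ such that $S:=Ae$ is simple and $\Br_P(e)\neq0$.
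\end{Def}

A $p$-group acts trivially on any line that it stabilizes. So $A$ is a permutation module, $A(K)=\bigoplus_{x\in C_N(K)}A_x$ for $K\le P$, and $S$ is a Dade $P$-algebra. Put $e_K=\Br_K(e)$. Then $S(K)=A(K)e_K$ is simple, and $(C_N(K),A(K),e_K)$ is a $P/K$-triple if $K\trianglelefteq P$. The \emph{codegrees} of the triple are
\[
\beta(K):=\frac{|C_N(K)|}{\sqrt{\dim S(K)}}.
\]
When $A=kN$ we denote the triple by $(N,\theta)$, where $\theta$ is the character of~$e$. We call the character $\theta_K$ of $e_K$ its \emph{correspondent}. It has defect zero, so $\beta(K)$ is an integer prime to~$p$. Since distinct blocks are orthogonal, $\theta_K$ determines~$\theta$.

\begin{Rem}\label{Rem:complements}
Let $\theta$ be any $P$-invariant character of $N$ of defect zero. Its block $e$ remains a block of $N\rtimes P$, whose defect groups are complements to~$N$. Thus the complements $P'$ for which $(N,\theta)$ is a $P'$-triple exist, and they form one $N$-conjugacy class.
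\end{Rem}

\begin{Lem}\label{Lem:congruence}
Let $(N,\theta)$ be a $P$-triple and $W$ the cap of~$S$. Then $\beta(1)\equiv\dim(W)\,\beta(P)$ modulo~$p$.
\end{Lem}

\begin{proof}
The coefficient of $1\in N$ in an element $a\in S$ is its matrix trace divided by~$\beta(1)$. The same holds in $S(P)$ with~$\beta(P)$, and $\Br_P$ preserves that coefficient. Apply this to a projection $a\in S^P$ onto a copy of~$W$. Its trace is $\dim W$, while $\Br_P(a)$ is a primitive idempotent of $S(P)$ and has trace one.
\end{proof}

\begin{Prop}\label{Prop:Green}
Let $P=\gen u$ have order $p$, let $\theta$ be a $P$-invariant character of $N$ of defect zero, and let $\chi$ extend $\theta$ to $\Gamma=N\rtimes P$. Then $(N,\theta)$ is a $P$-triple if and only if $\chi(u)\ne0$. In that case there is a number $\eta$ with $|\eta|=1$ such that $\chi(uc)=\eta\,\theta_P(c)$ for all $p$-regular $c\in C_N(P)$.
\end{Prop}

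\begin{proof}
Let $V$ be a lattice affording $\chi$, and lift $e$ to~$\OO$. Then $\End_\OO(V)\cong\OO Ne$ is a permutation $\OO P$-lattice, so $|\chi(u)|^2=\dim S(P)$. This proves the first claim.

Suppose that $S(P)\ne0$. Then $V$ has vertex~$P$. Apply Recollection~\ref{Rec:Green} to $H=N_\Gamma(P)=C_N(P)\times P$. We get $\Res^\Gamma_HV=V'\oplus V''$, with $V'$ the Green correspondent and $V''\in\MM(H;\mathfrak Y)$. No member of $\mathfrak Y$ contains the central element $u$ of~$H$, so the character of $V''$ vanishes at~$uc$. By Nagao's theorem $V'$ belongs to the block~$e_P$. That block is the tensor product of a matrix algebra with~$\OO P$, so the character of $V'$ is $\theta_P\times\psi$ for a character $\psi$ of~$P$. Take $\eta=\psi(u)$. Finally $|\chi(u)|^2=\theta_P(1)^2$ gives $|\eta|=1$.
\end{proof}

\section{The invariant $\delta$ of a triple}\label{sec:delta}

\begin{Hyp}
In this section and the next, $p$ is odd and $E\simeq C_p\times C_p$.
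\end{Hyp}

For an $E$-triple we put
\[
\delta(N,A,e):=\Big(\nu[S]\,,\ \beta(1)\,\beta(E)^p\prod_{|K|=p}\beta(K)\inv\Big)\ \in\ \bbZ\times\bbQ^\times.
\]

\begin{Thm}\label{Thm:delta}
The invariant $\delta$ is trivial for every $E$-triple.
\end{Thm}

Here we reduce the theorem to simple groups. The proof ends in Section~\ref{sec:simple}.

\begin{Lem}\label{Lem:unfaithful}
If $E$ does not act faithfully on $N$, then $\delta$ is trivial.
\end{Lem}

\begin{proof}
Let $K_0$ of order $p$ act trivially on $N$, hence on~$A$. Then $[S]$ is inflated from $E/K_0$. Moreover $\beta(K_0)=\beta(1)$, and $\beta(K)=\beta(E)$ for the $p$ other subgroups of order~$p$.
\end{proof}

\begin{Lem}\label{Lem:Clifford}
Let $(N,A,e)$ be an $E$-triple, let $M\trianglelefteq N$ be $E$-stable, and put $B=\bigoplus_{x\in M}A_x$. There is an $E$-fixed block $f$ of $B$ with $\Br_E(fe)\neq0$. For any such~$f$, with stabilizer $I\le N$, there are $E$-triples $(M,B,f)$ and $(I/M,C,e')$ such that $\delta(N,A,e)$ is the product of their invariants in $\bbZ\times\bbQ^\times$.
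\end{Lem}

\begin{proof}
We have $e=\sum_ffe$, and $\Br_E$ kills the sum over any nontrivial $E$-orbit of blocks~$f$. Hence $f$ exists. The simple $S$-module is projective over~$A$, so its restriction to $B$ is projective and semisimple. Thus $Bf$ is simple and $(M,B,f)$ is a triple.

Put $A_I=\bigoplus_{x\in I}A_x$. Then $A_Ife=fSf$, so $(I,A_I,fe)$ is a triple with Dade class~$[S]$. Let $K\le E$. The $C_N(K)$-conjugates of $f_K$ are $|C_N(K):C_I(K)|$ orthogonal idempotents. Their sum is central in $A(K)$ and is not orthogonal to~$e_K$, so it acts as the identity on~$S(K)$. Therefore
\[
\sqrt{\dim S(K)}=|C_N(K):C_I(K)|\,\sqrt{\dim (fSf)(K)},
\]
and the two triples have the same codegrees. So we may assume that $I=N$.

Now $Af=Bf\otimes C$, where $C$ is the centralizer of $Bf$ in~$Af$. By Skolem-Noether, $C$ is a twisted group algebra of~$N/M$, and it is $E$-stable. Write $e=f\otimes e'$. Then $S=Bf\otimes Ce'$ and $S(K)=(Bf)(K)\otimes(Ce')(K)$. So $(N/M,C,e')$ is a triple and the Dade classes add up. It remains to compare group orders. The algebra $(Af)(K)=A(K)f_K$ is a crossed product of $C_N(K)/C_M(K)$ over $(Bf)(K)$. It is also $(Bf)(K)\otimes C(K)$. Taking dimensions, we obtain $|C_N(K)|=|C_M(K)|\,|C_{N/M}(K)|$.
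\end{proof}

\begin{Cor}\label{Cor:solvable}
If $N$ is solvable then $\delta$ is trivial. In particular, for an abelian $p'$-group $T$ with an action of $E$ we have $|T|\,|C_T(E)|^p=\prod_{|K|=p}|C_T(K)|$.
\end{Cor}

\begin{proof}
By Lemma~\ref{Lem:Clifford} and induction, we may assume that $N$ is elementary abelian and irreducible under~$E$. By Schur's lemma, $E$ acts through a cyclic quotient, and Lemma~\ref{Lem:unfaithful} applies. For the last claim take the trivial character of~$T$.
\end{proof}

\begin{Prop}\label{Prop:reduction}
It suffices to prove Theorem~\ref{Thm:delta} when $N=L$ is a nonabelian simple group and $E\to\Out(L)$ is injective.
\end{Prop}

\begin{proof}
By induction and the above, we may assume that $N=L_1\times\cdots\times L_m$, with nonabelian simple factors permuted transitively by~$E$. The subalgebras $A_i\subseteq A$ over the $L_i$ commute, since their commutators define bimultiplicative maps on perfect groups. So $A=\bigotimes A_i$ and $S=\bigotimes S_i$.

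Suppose that $m>1$. The stabilizer $E_0$ of $L_1$ has order at most~$p$, and $S_1$ defines an $E_0$-triple, with codegrees $\beta_1$ say. The class $[S]$ is tensor induced from the finite group $\Dade(E_0)$, so $\nu[S]=0$. Counting fixed points in $N$ and in a product basis of $S$ gives $\beta(K)=\beta_1(K\cap E_0)^{|E:KE_0|}$. Hence $\beta(1)\beta(E)^p$ and $\prod_K\beta(K)$ both equal $\beta_1(1)^{p^2+p}$ if $E_0=1$, and both equal $\beta_1(1)^p\beta_1(E_0)^p$ if $|E_0|=p$.

So let $N=L$ be simple, with $E$ acting faithfully. Suppose that $1\neq u\in E$ acts on $L$ as conjugation by~$x$. As $L$ is perfect, $u$ acts on $A$ as conjugation by an element $\hat x\in A_x$ of order~$p$. The simple $S$-module is projective over $A$, hence free over $k\gen{\hat x}$. This forces $S(\gen u)=0$, a contradiction.
\end{proof}

\section{The case of simple groups}\label{sec:simple}

Let $(L,A,e)$ be an $E$-triple as in Proposition~\ref{Prop:reduction}. By the classification and the structure of outer automorphism groups \cite[Theorem~2.5.12]{GLS98}, the group $L$ is one of
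\[
\PSL_n^\eps(q)\ \textrm{ with }p\mid(n,q-\eps),\qquad E_6^\eps(q)\ \textrm{ with }p=3\mid q-\eps,\qquad \mathrm{P}\Omega_8^+(q)\ \textrm{ with }p=3.
\]
Here $\eps=\pm1$, and $q=q_0^p$ is a power of a prime~$\ell$. Let $\bG$ be the adjoint algebraic group and $F$ the standard Frobenius map, so that $\bG^F$ is the group of inner-diagonal automorphisms of~$L$. Write $F=\phi^p$, with $\phi$ the standard Frobenius map of the same type for~$q_0$.

The group $E$ is generated by two elements $\tau$ and $F_0$, where $F_0\in\bG^F\phi$. In the first two cases $\tau\in\bG^F$. In the third, $\tau$ lies in the $\bG^F$-coset of a standard triality. We regard $\tau$ and $F_0$ as endomorphisms of~$\bG$. As such they satisfy
\[
\tau^p=1,\qquad F_0^p=F,\qquad \tau F_0=F_0\tau.
\]
Indeed, each relation holds up to conjugation by an element of $\bG^F$ centralizing~$L$, and such an element is trivial. Put $F_i=\tau^iF_0$. The subgroups of order $p$ of $E$ are generated by $\tau,F_0,\ldots,F_{p-1}$.

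\begin{Lem}\label{Lem:divides}
The case $E_6^\eps(q)$ does not occur. If $L=\PSL_n^\eps(q)$ then $(q-\eps)_p$ divides~$n$.
\end{Lem}

\begin{proof}
Set $n=3$ in type~$E_6$. The Sylow $p$-subgroup $Z$ of the center of the simply connected cover of $\bG$ is cyclic of order~$n_p$. The map $F_0$ acts on it as the $r$-th power, where $r=\eps q_0\equiv1$ modulo~$p$. Lift $\tau$ to a $p$-element $t$ of the cover. Then $z=t\inv F_0(t)$ and $t^p$ belong to~$Z$, and $z^p=(t^p)^{r-1}$. If $n_p$ divided $r-1$, we would get $t\inv F(t)=z^p=1$ and so $\tau\in L$, which is false. Hence $n_p\ge p\,(r-1)_p=(q-\eps)_p$. In particular $n_p\ge p^2$.
\end{proof}

\begin{Rem}\label{Rem:enlarge}
Let $\hat L$ be the universal central $p'$-extension of~$L$. Since $L$ is perfect, $A$ is $E$-equivariantly isomorphic to $k\hat Lf$ for an $E$-fixed block $f$ of $kZ(\hat L)$. By Lemma~\ref{Lem:Clifford} and Corollary~\ref{Cor:solvable}, the triple $(\hat L,k\hat L,e)$ has the same~$\delta$. For $L=\mathrm{P}\Omega_8^+(q)$, triality fixes no nontrivial character of $Z(\hat L)$, so $A=kL$ and we use $L$ in place of~$\hat L$.

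Suppose next that $\hat L\trianglelefteq N$ with abelian $p'$-quotient, and that the action of $E$ extends to~$N$. Some $E$-fixed block $e'$ of $kN$ satisfies $\Br_E(e'e)\neq0$, and it has defect zero. For the same reasons, $(N,kN,e')$ has the same~$\delta$. So we may work with a triple $(N,\theta)$ for any convenient such~$N$.
\end{Rem}

\begin{Rec}[{\cite[\S1]{FS82}}]\label{Rec:hooks}
Let $G=\GL_n^\eps(q)$ and suppose that $d:=(q-\eps)_p>1$. The Jordan label of an irreducible character $\chi$ of $G$ involves integers $n_i\geq 1$ and nonempty partitions $\mu_i$ with $\sum n_i|\mu_i|=n$. Since $((\eps q)^a-1)_p=d\,a_p$, the hook formula gives
\begin{equation}\label{eq:hooks}
|G|_p/\chi(1)_p=\prod_i\prod_x d\,(n_ix)_p,
\end{equation}
where $x$ runs through the $|\mu_i|$ hook lengths of~$\mu_i$. If all $|\mu_i|=1$, then $\chi$ is a Deligne-Lusztig character $\pm R_\bT(\xi)$, of degree $|G|_{\ell'}/|\bT^F|$. If $p\mid n$ then \eqref{eq:hooks} always exceeds~$d$, so $\PGL_n^\eps(q)$ has no character of defect zero.
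\end{Rec}

When $d$ divides $n$, the Sylow $p$-subgroup $Z$ of $Z(G)$ lies in $\SL_n^\eps(q)$, and we put
\[
N(q):=\{g\in G\mid\det g\textrm{ has order prime to }p\}/Z.
\]
This is a normal subgroup of $G/Z$, with cyclic quotient of order~$d$. In the next lemma $q$ is any power of $\ell$ with $1<d\mid n$.

\begin{Lem}\label{Lem:diagonal}
Let $t\in G$ be a $p$-element inducing an automorphism $\tau$ of order $p$ of $N=N(q)$, and let $(N,\theta)$ be a $\gen\tau$-triple. Then $\theta$ extends to $G/Z$ and
\[
\beta(1)/\beta(\gen\tau)=|G:C_G(t)|_\ell.
\]
\end{Lem}

\begin{proof}
Let $\chi$ be an irreducible character of $G/Z$ above~$\theta$. Then $|G|_p/\chi(1)_p\le d^2$, with equality only if $\chi$ extends~$\theta$. By~\eqref{eq:hooks}, $\sum|\mu_i|\le2$. If this sum is $1$, then \eqref{eq:hooks} is $d\,n_p\ge d^2$. If it is~$2$, then \eqref{eq:hooks} is at least $d^2$, so $p$ divides no~$n_i$; this rules out $|\mu_1|=2$, because $p\mid n$. Thus $\chi$ extends $\theta$, and $\chi=\pm R_\bT(\xi)$, where $T=\bT^F$ has $|T|_p=d^2$ and $\xi$ is trivial on~$Z$. As $\det T=\det G$, the group $Z$ is the Sylow $p$-subgroup of $T\cap\SL_n^\eps(q)$, and $G/Z=N\cdot(T/Z)$.

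The element $tZ$ has order~$p$. It is not in $N$, since $\theta$ has defect zero and $\Br_{\gen\tau}(e)\neq0$. So Proposition~\ref{Prop:Green} gives $|\chi(t)|=\theta_{\gen\tau}(1)\ne0$. With $C=C_G(t)$, the character formula at semisimple elements \cite[Corollary~7.2]{DL76} reads
\[
\chi(t)=\pm\frac{|C|_{\ell'}}{|T|}\sum_{t'\in t^G\cap T}\xi(t').
\]
We may therefore assume that $t\in T$. All the $t'$ are $p$-elements of $T$ with the same determinant, so $t^G\cap T=t^G\cap tZ$. Let $a$ be the size of this set. Then $|\chi(t)|=a|C|_{\ell'}/|T|$. The class of $tZ$ in $G/Z$ has $|G:C|/a$ elements, and it is a single $N$-orbit. We conclude that
\[
\frac{\beta(1)}{\beta(\gen\tau)}=|N:C_N(\tau)|\,\frac{|\chi(t)|}{\chi(1)}=\frac{|G:C|}{a}\cdot\frac{a\,|C|_{\ell'}}{|G|_{\ell'}}=|G:C|_\ell.\qedhere
\]
\end{proof}

\begin{Prop}\label{Prop:A}
If $L=\PSL_n^\eps(q)$ then $\delta$ is trivial.
\end{Prop}

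\begin{proof}
The maps $\tau$ and $F_i$ act on $\GL_n$. By Lemma~\ref{Lem:divides} we have $n\geq 9$ and $\hat L=\SL_n^\eps(q)/Z$. By Remark~\ref{Rem:enlarge} we may consider a triple $(N,\theta)$ with $N=N(q)$.

The group $Z$ is cyclic of order $p\,(r-1)_p$ and $F_i$ acts on it as the $r$-th power, with $r=\eps q_0$. So $H^1(\gen{F_i};Z)=0$. Since $\GL_n^{F_i}$ is conjugate in $\GL_n$ to $\GL_n^\eps(q_0)$, it follows that $C_N(F_i)\simeq N(q_0)$. Each $F_i$ fixes $\tau\in\PGL_n$, so $\tau$ lifts to a $p$-element of $\GL_n^{F_i}$. All lifts of $\tau$ have the same centralizer in $\GL_n$. It is a Levi subgroup, of codimension $2m$ say. Lemma~\ref{Lem:diagonal}, for $q$ and for $q_0$, gives
\[
\beta(1)/\beta(\gen\tau)=q^m\qquad\textrm{and}\qquad\beta(\gen{F_i})/\beta(E)=q_0^m\quad(0\le i<p).
\]
As $q=q_0^p$, the second coordinate of $\delta$ is trivial.

Let $\gamma$ be the transpose-inverse automorphism. For $g\in G$, the elements $\gamma(g)$ and $g\inv$ are conjugate in $\GL_n$, hence in $G$ by Lang's theorem. Since $\theta$ extends to $G/Z$, we have ${}^\gamma\theta=\bar\theta$. The quotient $\bG^F\gen\phi/\Inn(N)\simeq C_d\rtimes C_p$ has only one subgroup isomorphic to $C_p\times C_p$, as $p$ is odd. Since $\gamma$ commutes with $\phi$, it normalizes $\Inn(N)E$. The kernel $Z(N)$ of $N\rtimes E\to\Inn(N)E$ is a $p'$-group, so ${}^\gamma E$ lifts to a complement of $N$ in $N\rtimes E$.

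Now $(N,\bar\theta)$ is a triple for ${}^\gamma E$. It is also a triple for~$E$, and $x\mapsto x\inv$ identifies its algebra with~$S^{\mathrm{op}}$. By Remark~\ref{Rem:complements}, we can modify $\gamma$ by an inner automorphism of $N$ so that it normalizes~$E$. Thus an automorphism of $E$ takes $[S]$ to $-[S]$, and $\nu[S]=0$.
\end{proof}

\tristars

For triality we need the correspondents of Deligne-Lusztig characters. The trace computation below is a case of the character formula of Digne-Michel~\cite{DM94}.

\begin{Lem}\label{Lem:torus}
Let $\bX$ be a connected reductive group with connected center in characteristic $\ell\ne p$, with Frobenius map~$F$. Let $\bT$ be an $F$-stable maximal torus with $p\nmid|\bT^F|$. Let $\sigma$ be an automorphism of order $p$ which commutes with~$F$, preserves a pinning based on~$\bT$, and has $\bX^\sigma$ connected. Let $\xi$ be a $\sigma$-invariant linear character of $\bT^F$ whose restriction $\xi'$ to $(\bT^\sigma)^F$ is in general position for~$\bX^\sigma$. Then $\xi$ is in general position, and $(\bX^F,\pm R_\bT(\xi))$ is a $\gen\sigma$-triple with correspondent $\pm R_{\bT^\sigma}(\xi')$.
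\end{Lem}

\begin{proof}
View $\xi$ as a character of the cocharacter lattice. If it killed a coroot, it would kill the sum of its $\sigma$-orbit, which is a coroot of~$\bX^\sigma$. But general position implies nonsingularity, and the converse holds for connected center \cite[5.15--5.18]{DL76}. So $\xi$ is in general position and $\theta=\pm R_\bT(\xi)$ is irreducible. It has defect zero since $p\nmid|\bT^F|$.

Let $\mathbf U$ be the unipotent radical of the Borel subgroup of the pinning, and let $Y=\{x\in\bX\mid x\inv F(x)\in\mathbf U\}$. The group $(\bX^F\times\bT^F)\rtimes\gen\sigma$ acts on~$Y$. The $\xi$-isotypic part of $H^*_c(Y)$ is concentrated in one degree, because $\xi$ is nonsingular (\cite[Corollary~9.9]{DL76}, and \cite{Haa86} for all~$q$). It therefore affords an extension $\chi$ of $\theta$ to $\bX^F\rtimes\gen\sigma$. In terms of Lefschetz numbers,
\[
\chi(\sigma c)=\pm\frac1{|\bT^F|}\sum_{t\in\bT^F}\xi(t)\inv\,\mathcal L((c,t)\sigma,Y)
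\]
for $p$-regular $c\in(\bX^\sigma)^F$. Write $t=t_0t_1$ according to $\bT^F=(\bT^\sigma)^F\times[\bT^F,\sigma]$. Then $\xi(t_1)=1$, and $(c,t)\sigma$ is conjugate to $(c,t_0)\sigma$, whose $p$-part is~$\sigma$. The fixed point formula \cite[Theorem~3.2]{DL76}, applied on $Y$ and on $Y^\sigma$, gives $\mathcal L((c,t_0)\sigma,Y)=\mathcal L((c,t_0),Y^\sigma)$. As $Y^\sigma$ is the analogous variety for $\bX^\sigma$, we get $\chi(\sigma c)=\pm R_{\bT^\sigma}(\xi')(c)$. We conclude by Proposition~\ref{Prop:Green}, since distinct characters of defect zero are linearly independent on $p$-regular elements.
\end{proof}

\begin{Rec}[{\cite[\S\S13.8--13.9]{Car85}}]\label{Rec:unipotent}
Let $x$ be a prime power not divisible by~$3$, and choose $r=\pm x$ with $r\equiv1$ modulo~$3$. Each adjoint group below has exactly one unipotent character of $3$-defect zero.
\[
\begin{array}{c|c|c}
&\textrm{degree}&\textrm{codegree}\\\hline
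G_2(x)&\frac12x(r-1)(r^3-1)&2x^5(r+1)(r^3+1)\\[2pt]
D_4(x)&\frac12x^3(r-1)^3(r^3-1)&2x^9(r+1)^3(r^2+1)^2(r^3+1)\\[2pt]
{}^3D_4(x)&\frac12x^3(r^3-1)^2&2x^9(r^3+1)^2(r^4-r^2+1)
\end{array}
\]
Every other character of $G_2(x)$ of $3$-defect zero is $\pm R_\bT(\xi)$ with $\xi$ in general position. Indeed, its Jordan correspondent is a unipotent character of defect zero of a proper semisimple centralizer. That centralizer cannot have type $A_1$ or $A_1\times A_1$, where the unipotent degrees are powers of $x$ although $3\mid x^2-1$. It cannot have type~$A_2$, where there is a central element of order~$3$. So it is a torus.
\end{Rec}

\begin{Prop}\label{Prop:D}
If $L=\mathrm{P}\Omega_8^+(q)$ then $\delta$ is trivial.
\end{Prop}

\begin{proof}
By Remark~\ref{Rem:enlarge} we may consider a triple $(N,\theta)$ with $N=\bG^F$. We use the following facts from \cite[\S\S4.7 and~4.9]{GLS98}. Let $X$ be an adjoint group $D_4(x)$ or ${}^3D_4(x)$. The elements of order $3$ in a triality coset of $X$ which are $\bG$-conjugate to the standard triality form one $X$-class, with centralizer $G_2(x)$. For any other element of order~$3$ in the coset, the centralizer has a nontrivial normal $3$-subgroup if $\ell=3$, and is $\PGL_3^\eps(x)$ with $x\equiv\eps$ modulo~$3$ if $\ell\ne3$. By Recollection~\ref{Rec:hooks}, these other centralizers have no character of defect zero.

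Hence $\tau$ is conjugate to the standard triality, and $\bH=\bG^\tau$ has type~$G_2$. The groups $C_N(K)$ are
\[
\begin{array}{c|ccccc}
K&1&\gen\tau&\gen{F_0}&\gen{F_1},\ \gen{F_2}&E\\\hline
C_N(K)&D_4(q_0^3)&G_2(q_0^3)&D_4(q_0)&{}^3D_4(q_0)&G_2(q_0).
\end{array}
\]
The order formulas give
\begin{equation}\label{eq:orders}
|D_4(q_0^3)|\,|G_2(q_0)|^3=|G_2(q_0^3)|\,|D_4(q_0)|\,|{}^3D_4(q_0)|^2.
\end{equation}
In each of the three cases below we check the relation between the codegrees and show that $\theta$ is real. The latter implies $S\simeq S^{\mathrm{op}}$, so that $\nu[S]=0$.

Suppose first that $\ell=3$. Each $\theta_K$ is the Steinberg character times a linear character of order at most two. So $\theta$ is real and $\beta(K)=|C_N(K)|_{3'}$. We conclude by~\eqref{eq:orders}.

Suppose next that $\ell\ne3$ and $\theta_E=\pm R_{\bT_0}(\xi_0)$, for an $F_0$-stable maximal torus $\bT_0$ of $\bH$ and $\xi_0$ in general position. Then $\bT=C_\bG(\bT_0)$ is a maximal torus of $\bG$ stable under $F_0$, we have $\bT^\tau=\bT_0$, and $\tau$ preserves a pinning based on~$\bT$. Put $T=\bT^F$. The group $C_T(E)=\bT_0^{F_0}$ has order prime to~$3$, since $\theta_E$ has defect zero. Hence so does~$T$. Extend $\xi_0$ to a character $\xi$ of $T$ trivial on $[T,E]$, and let $R_K$ be the Deligne-Lusztig character of $C_N(K)$ attached to $C_T(K)$ and the restriction of~$\xi$.

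We apply Lemma~\ref{Lem:torus} to $(\bG,F_i,\tau)$. We then apply it to $\bH^3$, with Frobenius map $(x,y,z)\mapsto(F_0z,F_0x,F_0y)$ and $\sigma(x,y,z)=(y,z,x)$; the finite group here is $\bH^F$, with $\sigma$ acting as~$F_0$. Finally we apply it to $(\bG,F,\tau)$. A character is determined by its correspondent, so $\theta_K=\pm R_K$ for all~$K$. Thus $\beta(K)=|C_N(K)|_\ell\,|C_T(K)|$, and the relation follows from \eqref{eq:orders} and Corollary~\ref{Cor:solvable}. The Weyl group contains the central element~$-1$, so $\theta$ is real.

Suppose finally that $\ell\ne3$ and that $\theta_E$ is unipotent. We claim that every $E$-invariant character of $C_N(K)$ of defect zero gives an $E/K$-triple. Proceeding in steps of order $3$, it suffices to treat a single automorphism, and we use Remark~\ref{Rem:complements}. For $\tau$, the first paragraph shows that only one class of complements is possible. For $F_0$, all elements of order $3$ in the coset are conjugate, by Lang's theorem. This proves the claim.

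The claim applies to the unipotent character $\upsilon$ of $C_N(K)$ of defect zero, which is $E$-invariant and real by uniqueness. Its correspondent on $C_N(E)$ must be unipotent, for otherwise the previous case would make $\upsilon$ a Deligne-Lusztig character in general position. So that correspondent is~$\theta_E$, and $\theta_K=\upsilon$. By Recollection~\ref{Rec:unipotent} with $r=\pm q_0$, both $\beta(1)\beta(E)^3$ and $\prod_K\beta(K)$ equal
\[
16\,q_0^{42}\,(r+1)^3(r^3+1)^6(r^6+1)^2(r^9+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:delta}]
Combine Proposition~\ref{Prop:reduction}, Lemma~\ref{Lem:divides} and Propositions~\ref{Prop:A} and~\ref{Prop:D}.
\end{proof}

\section{Gluing the sources}\label{sec:sources}

We return to a block of an arbitrary finite group $G$, as in the Introduction. For the moment $p$ is any prime.

\begin{Not}
For centric $Q\le D$, put $\bar C_Q=C_G(Q)/Z(Q)$. The image $\bar e_Q$ of $e_Q$ in $k\bar C_Q$ is a block of defect zero. The group $N_G(Q,e_Q)$ acts on
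\[
S_Q:=k\bar C_Q\bar e_Q=\End_k(V_Q),
\]
and $Q$ acts trivially. If $Q\le R\le D$, then $R$ is centric and $Z(R)=Z(Q)\cap C_G(R)$, so we may regard $\bar C_R$ as a subgroup of~$\bar C_Q$.
\end{Not}

\begin{Lem}\label{Lem:corner}
Let $Q\trianglelefteq R\le D$ with $Q$ centric. Then $(\bar C_Q,k\bar C_Q,\bar e_Q)$ is an $R/Q$-triple, with $\beta(1)=\beta_Q$ and $\beta(R/Q)=\beta_R$. The inclusion $\bar C_R\le\bar C_Q$ identifies $S_R$ with $\bar e_R\,S_Q(R)\,\bar e_R$.
\end{Lem}

\begin{proof}
Block idempotents are supported on $p$-regular elements, and $C_G(Q)\to\bar C_Q$ is an $R$-equivariant bijection on such elements. So $\Br_{R/Q}(\bar e_Q)$ is the image of $\Br_R(e_Q)$. Thus $\Br_{R/Q}(\bar e_Q)\bar e_R=\bar e_R\ne0$, and we have a triple.

Let $C$ be the centralizer of $R$ in~$\bar C_Q$. Its preimage in $C_G(Q)$ normalizes $R$ and acts trivially on $Q$ and on $R/Q$, so it induces a $p$-group of automorphisms of~$R$. Hence $\bar C_R$ is normal in $C$, of $p$-power index. The block $\Br_{R/Q}(\bar e_Q)$ of $C$ covers $\bar e_R$, so its defect groups have order $|I:\bar C_R|$, where $I$ is the stabilizer of $\bar e_R$ in~$C$. Since it has defect zero, $I=\bar C_R$. Therefore its simple module is induced from~$V_R$, which gives the codegree, and $\bar e_R\,kC\,\bar e_R=k\bar C_R\bar e_R$.
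\end{proof}

In particular $S_Q$ is a Dade $N_D(Q)/Q$-algebra. Its class is the $w_Q$ of~\eqref{eq:two-classes}. By Lemma~\ref{Lem:corner} and Recollection~\ref{Rec:Dade}\,(1), for $Q\le R\trianglelefteq U\le N_D(Q)$ we have
\begin{equation}\label{eq:compatible}
\Defres^{N_D(Q)/Q}_{U/R}(w_Q)=\Res^{N_D(R)/R}_{U/R}(w_R).
\end{equation}

\begin{Thm}[Gluing of sources]\label{Thm:sources}
Let $p$ be odd. Then $\beta_Q/\beta_D\in\Lambda$ for every centric~$Q$. Let $h(Q)=\lambda(\beta_Q/\beta_D)$ for centric $Q$ and $h(Q)=0$ otherwise. Then $v=\Psi_D(h)$ is $\FF$-stable and $\Defres^D_{N_D(Q)/Q}(v)=w_Q$ for all centric~$Q$.
\end{Thm}

\begin{proof}
Let $R<U\le D$ be centric with $|U:R|=p$. By Lemmas~\ref{Lem:congruence} and~\ref{Lem:corner}, the ratio $\beta_R/\beta_U$ is congruent to $1$ modulo $p$ if $\Res_{U/R}(w_R)=0$, and to $-1$ otherwise. Joining $Q$ to $D$ by steps of index $p$, we find that $\beta_Q/\beta_D\in\Lambda$. So $h$ is defined, and \eqref{eq:Psi} gives
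\begin{equation}\label{eq:sections}
\Defres^D_{U/R}(v)=\Res^{N_D(R)/R}_{U/R}(w_R).
\end{equation}

Now let $R\trianglelefteq U\le D$ be centric with $U/R\simeq C_p\times C_p$. Apply Theorem~\ref{Thm:delta} to the $U/R$-triple of Lemma~\ref{Lem:corner}. It says that $\nu$ vanishes on $\Res_{U/R}(w_R)$ and that $\beta_R\,\beta_U^p=\prod_{R<K<U}\beta_K$. Dividing by $\beta_D^{p+1}$ and applying $\lambda$, we get
\[
h(R)+p\,h(U)=\sum_{R<K<U}h(K).
\]
By~\eqref{eq:Psi}, $\nu$ vanishes on $\Defres^D_{U/R}(v)$ as well. These two classes have the same deflation to each $U/K$, by \eqref{eq:compatible} and the case of index~$p$. So \eqref{eq:sections} holds for $U/R$ too, by Recollection~\ref{Rec:Dade}\,(3).

Let $Q$ be centric. By \eqref{eq:compatible} and \eqref{eq:sections}, the classes $\Defres^D_{N_D(Q)/Q}(v)$ and $w_Q$ agree on all sections isomorphic to $C_p$ or $C_p\times C_p$. They are equal by Recollection~\ref{Rec:Dade}\,(4).

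Finally, $h$ is constant on $\FF$-isomorphism classes of subgroups. For any subgroup $Q\le D$ and any $\varphi\colon Q\to D$ in~$\FF$, we thus have $\Res_\varphi(v)=\Psi_Q(h\circ\varphi)=\Res^D_Q(v)$.
\end{proof}

For the next section we need a version of $-v$ on which $\FF^c$ acts.

\begin{Cor}\label{Cor:model}
Let $p$ be odd. There are vector spaces $W_Q$, for $Q$ centric, depending functorially on the isomorphisms of~$\FF^c$, with the following properties. The algebra $\Sigma_Q=\End_k(W_Q)$ is a Dade $N_D(Q)/Q$-algebra of class~$-w_Q$. For $Q\trianglelefteq R$ there are isomorphisms $\Sigma_Q(R)\cong\Sigma_R$, natural for $\FF$-isomorphisms of the pair $(Q,R)$, and transitive for $Q\le R\le U$ with $Q,R\trianglelefteq U$.
\end{Cor}

\begin{proof}
For centric $U$ and $Q$, let $X_U(Q)$ be two copies of $\Inn(U)\backslash\Hom_\FF(Q,U)$. The group $\Inn(Q)$ acts trivially on it. For $Q\trianglelefteq R$, restriction is a bijection $X_U(R)\to X_U(Q)^R$. It is injective because two morphisms agreeing on a centric subgroup $Q$ differ by conjugation by an element of $Z(Q)$ \cite[Proposition~A.8]{BLO03}. It is surjective because, if the class of $\varphi$ is $R$-fixed, the extension axiom extends $\varphi$ to $R$ with image in $U\,C_D(\varphi Q)=U$.

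Let $\omega_U(Q)$ be $1$ if $X_U(Q)\ne\varnothing$ and $0$ otherwise. By unitriangularity we can write $-h=\sum_Un_U\omega_U$ on centric subgroups, with $n_U\in\bbZ$. Put $W_Q=\bigotimes_U(\Delta X_U(Q))^{\otimes n_U}$, where negative powers are powers of the dual. Then $[\Sigma_Q]=-w_Q$ by Theorem~\ref{Thm:sources}, and the isomorphisms come from~\eqref{eq:Sigma}.
\end{proof}

\section{Gluing the cocycles}\label{sec:cocycles}

We now follow morphisms through the additive quotients of Section~\ref{sec:prelim}.

\begin{Not}
Let $S$ be a Dade $P$-algebra. An \emph{automorphism} $g$ of $(P,S)$ is a pair of automorphisms of $P$ and $S$ such that $g({}^ua)={}^{g(u)}g(a)$. It induces an automorphism of~$S(P)$. We write $\Lift(g,S)$ for the $k^\times$-torsor of units of $S$ that induce $g$ by conjugation.
\end{Not}

\begin{Prop}[Transport]\label{Prop:transport}
For all Dade $P$-algebras $S$ with $[S]=0$, and for all Dade $P$-algebras if $p=2$, there are isomorphisms of torsors
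\[
\pi=\pi_{P,S}\colon\Lift(g,S)\to\Lift(g,S(P)),
\]
natural for isomorphisms of $(P,S)$, with the following properties.
\begin{enumerate}[\rm(a)]
\item We have $\pi(ss')=\pi(s)\pi(s')$. If $g$ is trivial on $P$ and $s\in S^P$, then $\pi(s)=\Br_P(s)$.
\item If $f\in S^P$ is an idempotent fixed by $g$ with $\Br_P(f)\ne0$, then $\pi_{P,fSf}(fs)=\Br_P(f)\,\pi_{P,S}(s)$.
\item If $Q\trianglelefteq P$ is $g$-stable, then $\pi_{P,S}=\pi_{P/Q,S(Q)}\circ\pi_{Q,S}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Suppose that $[S]=0$, so that $S=\End_k(V)$ for a permutation module~$V$. By uniqueness of the action on $V$, a lift $s$ of $g$ is an isomorphism of $kP$-modules $V\to g^*V$. Take its image in $\overline\MM(P)$ and apply $\Hom_{\overline\MM(P)}(k,-)$. We obtain a unit $\pi(s)$ of $\End_k(V(P))=S(P)$ lifting~$g$. Properties (a) and (b) follow from functoriality. Recollection~\ref{Rec:Brauer} gives (c), and also
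\begin{equation}\label{eq:tensor}
\pi(s\otimes s')=\pi(s)\otimes\pi(s')
\end{equation}
for two algebras of class zero.

Now let $p=2$. Call a Dade algebra \emph{rational} if it is given as $\Sigma=k\otimes\End_{\bbF_2}(V_0)$ for an $\bbF_2P$-module~$V_0$. Then $\Sigma(P)$ also comes from a matrix algebra over~$\bbF_2$, by Wedderburn's theorem. Since $\bbF_2^\times=1$, an automorphism of $(P,\Sigma)$ defined over $\bbF_2$ has unique lifts $t\in\Sigma$ and $t'\in\Sigma(P)$ defined over~$\bbF_2$. If $[\Sigma]=0$ then $\pi(t)=t'$, because Brauer quotients commute with field extensions.

Assume that $[S]$ is in the image of~$\Psi_P$. Then $-[S]$ is the class of a rational~$\Sigma$. Cut $\Sigma$ by a primitive idempotent of $\End_{\bbF_2P}(V_0)$ with nonzero Brauer image. The new $V_0$ has a local endomorphism ring with residue field~$\bbF_2$, so $k\otimes V_0$ is the cap. As $g$ fixes $[S]$, the Noether-Deuring theorem gives $g^*V_0\simeq V_0$. So $g|_P$ extends to an automorphism of $(P,\Sigma)$ defined over~$\bbF_2$. For any rational $\Sigma$ of class $-[S]$ with such an automorphism, define $\pi_{P,S}$ by
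\[
\pi_{P,S\otimes\Sigma}(s\otimes t)=\pi_{P,S}(s)\otimes t'.
\]
Two choices $\Sigma_1,\Sigma_2$ give the same result. To see this, apply \eqref{eq:tensor} to both sides of
\[
(S\otimes\Sigma_1)\otimes(\Sigma_1^{\mathrm{op}}\otimes\Sigma_2)\cong(S\otimes\Sigma_2)\otimes(\Sigma_1\otimes\Sigma_1^{\mathrm{op}}).
\]
Naturality and (a)--(c) are now inherited from $S\otimes\Sigma$.

For arbitrary $S$, the class $[S\otimes S]$ is in the image of~$\Psi_P$. As squaring is bijective on $k^\times$, the formula $\pi(s)\otimes\pi(s)=\pi_{P,S\otimes S}(s\otimes s)$ defines $\pi$, and all properties are again inherited.
\end{proof}

\begin{Rem}
For a triple $(N,\theta)$ with $[S]=0$, the module $V(P)$ is the Green correspondent of the $k[N\rtimes P]$-module~$V$, and $\pi(s)$ is the image of $s\colon V\to g^*V$ under the inverse of the Green equivalence, when $g$ comes from an automorphism of $N\rtimes P$.
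\end{Rem}

\begin{Not}
Let $a\colon Q\to Q'$ be an isomorphism in~$\FF^c$. Consider the pairs $(g,s)$, where $g\in G$ induces $a$ and conjugates $e_Q$ to $e_{Q'}$, and where $s\colon V_Q\to V_{Q'}$ is a linear bijection with $s\circ c={}^gc\circ s$ for all $c\in C_G(Q)$. Let $L_a$ be the set of their classes $[g,s]$ modulo $(g,s)\sim(gc,sc)$. It is a $k^\times$-torsor. Componentwise composition makes the $L_a$ into the morphisms of a groupoid. Its automorphism group $\hAut(Q)$ at $Q$ is the central extension of $\Aut_\FF(Q)$ that defines $\alpha_Q^{-1}$; see \cite[\S4]{KLLS19}. For $Q\le R$, let $\hAut(R)_Q\le\hAut(R)$ be the stabilizer of~$Q$.
\end{Not}

\begin{Prop}\label{Prop:rho}
For centric $Q\le R$ there are $k^\times$-equivariant homomorphisms $\rho^R_Q\colon\hAut(R)_Q\to\hAut(Q)$ lifting restriction. They commute with conjugation by $\FF$-isomorphisms of the pair $(Q,R)$. They satisfy $\rho^Q_Q=\mathrm{id}$, and $\rho^U_Q=\rho^R_Q\rho^U_R$ on the stabilizer of $Q\le R\le U$.
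\end{Prop}

\begin{proof}
Take $W_Q$ as in Corollary~\ref{Cor:model} if $p$ is odd, and $W_Q=k$ if $p=2$. For $a\in\Aut_\FF(Q)$, let $t_a\in\Sigma_Q$ be its action on~$W_Q$. Proposition~\ref{Prop:transport} applies to $\tilde S_Q=S_Q\otimes\Sigma_Q$. If $Q\trianglelefteq R$, then $\tilde S_R=\bar e_R\,\tilde S_Q(R)\,\bar e_R$ by Lemma~\ref{Lem:corner}. These identifications are natural and transitive, since on the first factor they come from inclusions of groups.

Let $Q\trianglelefteq R$ and let $[g,s']\in\hAut(R)_Q$ lie over~$b$. Then $g$ fixes $e_Q$ and gives an automorphism of $(R/Q,\tilde S_Q)$. There is a unique $s\in\Lift(g,S_Q)$ with
\[
\bar e_R\,\pi_{R/Q,\tilde S_Q}(s\otimes t_{b|_Q})=s'\otimes t_b.
\]
Set $\rho^R_Q[g,s']=[g,s]$. By~(a), replacing $(g,s')$ by $(gc,s'c)$ with $c\in C_G(R)$ replaces $s$ by~$sc$. So $\rho^R_Q$ is well-defined. It is multiplicative by (a), and natural. Now suppose that $Q\le R\le U$ with $Q,R\trianglelefteq U$. Apply (c) to $R/Q\trianglelefteq U/Q$, and then (b) to the idempotent $\bar e_R$ of $\tilde S_Q(R)$. This gives
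\begin{equation}\label{eq:normal-transitive}
\rho^U_Q=\rho^R_Q\,\rho^U_R.
\end{equation}

For arbitrary centric $Q\le U$, fix $\hat b\in\hAut(U)_Q$ over~$b$. There is a $b$-stable subnormal chain from $Q$ to $U$, for instance the chain of successive normalizers. Applying the maps $\rho$ along it gives an element $\hat b_Q\in\hAut(Q)$. We show by induction on $|U:Q|$ that it does not depend on the chain. By induction $\hat b_R$ is well-defined for $b$-stable $R>Q$. We must see that $\rho^R_Q(\hat b_R)$ is the same for all $b$-stable $R$ with $Q<R\le N_U(Q)$. By~\eqref{eq:normal-transitive}, it does not change when $R$ is replaced by its normalizer in $N_U(Q)$. After finitely many replacements we reach $N_U(Q)$, which proves the independence.

Set $\rho^U_Q(\hat b)=\hat b_Q$. The chain of normalizers shows that this is a natural homomorphism, and concatenation of chains gives transitivity.
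\end{proof}

\begin{Lem}[Compare \cite{Pui15}]\label{Lem:assemble}
The torsors $L_a$ extend to $k^\times$-torsors $L_\varphi$ for all morphisms $\varphi$ of $\FF^c$, with an associative composition $L_\psi\otimes L_\varphi\to L_{\psi\varphi}$.
\end{Lem}

\begin{proof}
Write $\varphi\colon Q\to R$ as an isomorphism $a\colon Q\to\varphi Q$ followed by an inclusion. For $\hat c\in\hAut(R)_{\varphi Q}$, put $\rho_\varphi(\hat c)=\hat a\inv\rho^R_{\varphi Q}(\hat c)\,\hat a$, with any $\hat a\in L_a$. By Proposition~\ref{Prop:rho}, $\rho_{\psi\varphi}=\rho_\varphi\rho_\psi$ wherever the right-hand side is defined.

Choose a representative $\varphi_0$ in each isomorphism class of non-invertible arrows. Let $L_\varphi$ be the set of pairs $(\hat b,\hat a)\in L_b\times L_a$, for isomorphisms $a,b$ with $\varphi=b\varphi_0a$, modulo $(\hat b\hat c,\hat a)\sim(\hat b,\rho_{\varphi_0}(\hat c)\hat a)$. This is a $k^\times$-torsor. The lifts of isomorphisms act on these torsors from both sides, and
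\begin{equation}\label{eq:stabilizer}
\hat c\,l=l\,\rho_\varphi(\hat c)\qquad\textrm{for }l\in L_\varphi\textrm{ and }\hat c\in\hAut(R)_{\varphi Q}.
\end{equation}

For composable non-invertible arrows we want isomorphisms $\mu\colon L_\psi\otimes L_\varphi\to L_{\psi\varphi}$ satisfying
\[
\mu(\hat c\,l\,\hat b\inv\otimes\hat b\,l'\,\hat a\inv)=\hat c\,\mu(l\otimes l')\,\hat a\inv
\]
for all lifts $\hat a,\hat b,\hat c$ of isomorphisms. An automorphism $(c,b,a)$ of the chain $(\psi,\varphi)$ lifts to $(\hat c,\rho_\psi\hat c,\rho_{\psi\varphi}\hat c)$, which acts trivially on all three torsors by~\eqref{eq:stabilizer}. So $\mu$ can be chosen freely on one chain in each isomorphism class, and is then determined. The resulting composition is associative whenever one of the three arrows is invertible.

The isomorphism classes of chains of $n$ non-invertible arrows in $\FF^c$ are the $n$-simplices of a regular $\Delta$-complex, the orbit space of~$\FF^c$. The failure of associativity is a $3$-cochain on it with values in~$k^\times$. Comparing the five bracketings of four arrows shows that it is a cocycle. Rescaling $\mu$ changes it by an arbitrary coboundary. Since the orbit space is contractible by Linckelmann's theorem \cite[Theorem~1.1]{Lin09}, we can make $\mu$ associative.
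\end{proof}

\begin{Thm}[Gluing of cocycles]\label{Thm:cocycles}
For every prime $p$, there is a class $\alpha\in H^2(\FF^c;k^\times)$ restricting to $\alpha_Q$ for every centric~$Q$.
\end{Thm}

\begin{proof}
Choose $l_\varphi\in L_\varphi$ for each $\varphi$ and define $\alpha$ by $l_{\psi\varphi}=\alpha(\psi,\varphi)\,l_\psi l_\varphi$. This is a cocycle by Lemma~\ref{Lem:assemble}. On $\Aut_\FF(Q)$ it is inverse to the class of $\hAut(Q)$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{Exa}[Coprime actions]
Let $p$ be odd and let $E\simeq C_p\times C_p$ act on a $p'$-group~$N$. Every $E$-invariant irreducible character $\theta$ gives a triple, and the $\theta_K$ are its Glauberman correspondents. Comparing Theorem~\ref{Thm:intro-Wielandt} for $\theta$ and for the trivial character, we find
\[
\theta(1)\,\theta_E(1)^p=\prod_{|K|=p}\theta_K(1).
\]
\end{Exa}

\begin{Exa}[The prime three]
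For $p=3$ we may let $\lambda(x)$ be the sum of the valuations of $x$ at the primes congruent to $2$ modulo~$3$. The glued source of any $3$-block is then obtained by counting those prime factors in the integers~\eqref{eq:betaQ}.
\end{Exa}

\begin{Exa}[No universal transport for odd $p$]\label{Exa:no-transport}
Let $p$ be odd. The maps of Proposition~\ref{Prop:transport} cannot be extended to all Dade algebras so that (a) and (c) hold. Indeed, let $E=\bbF_p^2$, let $V=\Omega^2k$ over $E\rtimes\GL_2(p)$, and let $S=\End_k(V)$. Then $S(E)=k$. By~(a), applying $\pi_{E,S}$ to the action on $V$ would give a linear character of $\GL_2(p)$. It would be trivial on the matrix $g=-1$, which lies in the commutator subgroup. On the other hand, let $K<E$ have order~$p$. Over $K$, the module $V$ is $k$ plus a free module, and
\[
V(K)=\hat H^0(K;\Omega^2k)\cong H_1(K;k)
\]
is a line on which $g$ acts by~$-1$. As $S(K)=k$, property~(c) would give the value $-1$ at~$g$, a contradiction.
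\end{Exa}

\begin{thebibliography}{KLLS19}

\bibitem[Alp01]{Alp01} J.~L. Alperin, \emph{A construction of endo-permutation modules}, J. Group Theory 4 (2001), 3--10.

\bibitem[BD20]{BD} P. Balmer and I. Dell'Ambrogio, \emph{Green equivalences in equivariant mathematics}, arXiv preprint, January 2020.

\bibitem[Bou00]{Bou00} S. Bouc, \emph{Tensor induction of relative syzygies}, J. Reine Angew. Math. 523 (2000), 113--171.

\bibitem[Bou04]{Bou04} S. Bouc, \emph{A remark on the Dade group and the Burnside group}, J. Algebra 279 (2004), 180--190.

\bibitem[Bou06]{Bou06} S. Bouc, \emph{The Dade group of a $p$-group}, Invent. Math. 164 (2006), 189--231.

\bibitem[Bou09]{Bou09} S. Bouc, \emph{Gluing endo-permutation modules}, J. Group Theory 12 (2009).

\bibitem[BT00]{BT00} S. Bouc and J. Th\'evenaz, \emph{The group of endo-permutation modules}, Invent. Math. 139 (2000), 275--349.

\bibitem[BT08]{BT08} S. Bouc and J. Th\'evenaz, \emph{Gluing torsion endo-permutation modules}, J. London Math. Soc. 78 (2008).

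\bibitem[BLO03]{BLO03} C. Broto, R. Levi and B. Oliver, \emph{The homotopy theory of fusion systems}, J. Amer. Math. Soc. 16 (2003), 779--856.

\bibitem[CT05]{CT05} J.~F. Carlson and J. Th\'evenaz, \emph{The classification of torsion endo-trivial modules}, Ann. of Math. 162 (2005), 823--883.

\bibitem[Car85]{Car85} R.~W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[CY18]{CY} O. Co\c{s}kun and E. Yal\c{c}{\i}n, \emph{Obstructions for gluing biset functors}, arXiv:1807.01107.

\bibitem[Dad78]{Dad78} E.~C. Dade, \emph{Endo-permutation modules over $p$-groups, I and II}, Ann. of Math. 107 and 108 (1978).

\bibitem[DL76]{DL76} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem[DM94]{DM94} F. Digne and J. Michel, \emph{Groupes r\'eductifs non connexes}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 345--406.

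\bibitem[FS82]{FS82} P. Fong and B. Srinivasan, \emph{The blocks of finite general linear and unitary groups}, Invent. Math. 69 (1982), 109--153.

\bibitem[GLS98]{GLS98} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem[Gre72]{Gre72} J.~A. Green, \emph{Relative module categories for finite groups}, J. Pure Appl. Algebra 2 (1972), 371--393.

\bibitem[Haa86]{Haa86} B. Haastert, \emph{Die Quasiaffinit\"at der Deligne-Lusztig-Variet\"aten}, J. Algebra 102 (1986), 186--193.

\bibitem[KLLS19]{KLLS19} R. Kessar, M. Linckelmann, J. Lynd and J. Semeraro, \emph{Weight conjectures for fusion systems}, Adv. Math. 357 (2019); arXiv:1810.01453.

\bibitem[KP90]{KP90} B. K\"ulshammer and L. Puig, \emph{Extensions of nilpotent blocks}, Invent. Math. 102 (1990), 17--71.

\bibitem[Lib10]{Lib10} A. Libman, \emph{The gluing problem does not follow from homological properties of $\Delta_p(G)$}, Homology Homotopy Appl. 12 (2010), 1--10.

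\bibitem[Lin04]{Lin04} M. Linckelmann, \emph{Fusion category algebras}, J. Algebra 277 (2004), 222--235.

\bibitem[Lin09]{Lin09} M. Linckelmann, \emph{The orbit space of a fusion system is contractible}, Proc. London Math. Soc. 98 (2009), 191--216.

\bibitem[Lin18]{Lin18} M. Linckelmann, \emph{The block theory of finite group algebras, I and II}, Cambridge University Press, 2018.

\bibitem[LM09]{LM09} M. Linckelmann and N. Mazza, \emph{The Dade group of a fusion system}, J. Group Theory 12 (2009), 55--74.

\bibitem[Par10]{Par10} S. Park, \emph{The gluing problem for some block fusion systems}, J. Algebra 323 (2010).

\bibitem[Pui09]{Pui09} L. Puig, \emph{Frobenius categories versus Brauer blocks}, Progress in Mathematics 274, Birkh\"auser, 2009.

\bibitem[Pui15]{Pui15} L. Puig, \emph{Beyond a question of Markus Linckelmann}, arXiv:1507.04278.

\bibitem[Sal08]{Sal08} A. Salminen, \emph{On the sources of simple modules in nilpotent blocks}, J. Algebra 319 (2008).

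\bibitem[Wie60]{Wie60} H. Wielandt, \emph{Beziehungen zwischen den Fixpunktzahlen von Automorphismengruppen einer endlichen Gruppe}, Math. Z. 73 (1960), 146--158.

\end{thebibliography}

\end{document}
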